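\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dist}{\mathrm{dist}}

\title{An explicit upper bound for the chemical distance exponent in two-dimensional critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in critical site percolation on the triangular lattice, the expected length of the shortest open crossing of a box of side length $n$ is at most $Cn^{296/243}$. The chemical distance exponent is therefore less than $1.22$. The best previous bound, due to Damron, Hanson and Sosoe, was $4/3-\delta$ for an unspecified $\delta>0$; simulations give $1.131$. Conformal invariance enters only through Cardy's formula, so our bound also holds for bond percolation on $\mathbb{Z}^2$, given the recently announced proof of that formula.

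The crossing is built by pushing the lowest and highest crossings toward each other, one layer at a time. Its length is controlled by an explicit integral operator, which we obtain from the conformal welding of quantum disks.
\end{abstract}

\section{Introduction}

This paper concerns the shortest open crossing of a box $B(n)$ of side length $2n$ in planar critical percolation. We construct a crossing whose expected length is $O(n^{1.22})$. By comparison, the lowest crossing has expected length $n^{4/3+o(1)}$.

\begin{thm}\label{thm: main}
Consider critical site percolation on the triangular lattice. Let $H_n$ be the event that $B(n)$ has a horizontal open crossing, and on $H_n$ let $S_n$ be the number of edges of the shortest one. There is a constant $C$ such that
\begin{equation}\label{eqn: main}
\EE[S_n\mid H_n]\le Cn^{296/243}\quad\text{for all }n\ge1.
\end{equation}
The same is true for critical bond percolation on $\mathbb{Z}^2$, provided Cardy's formula holds for that model.
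\end{thm}

Cardy's formula was proved on the triangular lattice by Smirnov \cite{Smirnov}. For $\mathbb{Z}^2$, it is one of the results of the recent preprint \cite{OpenAI}. We have not verified that work, and the triangular case of the theorem does not depend on it.

The quantity $S_n$ is the \underline{chemical distance} between the two sides of the box. Its growth exponent $d_{\min}$ is the subject of \cite[Problem 3.3]{Schramm}, and simulations give $d_{\min}=1.13077(2)$ \cite{ZYDZ}. Aizenman and Burchard \cite{AB} showed that $S_n$ grows faster than $n^{1+c}$ for some $c>0$. Upper bounds have come from comparison with the length $L_n$ of the lowest crossing, whose mean on the triangular lattice is $n^{4/3+o(1)}$ \cite{MZ}. Damron, Hanson and Sosoe answered a question of Kesten and Zhang \cite{KZ} by proving that $S_n=o(L_n)$ in probability \cite{DHS1}. They then showed in \cite{DHS2} that
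\begin{equation}\label{eqn: dhs}
\EE[S_n\mid H_n]\le Cn^{-\delta}\,\EE[L_n\mid H_n]
\end{equation}
for some $\delta>0$. Their argument needs no conformal invariance, but it does not provide a value of $\delta$.

More recently, Miller and Yuan \cite{MY} constructed a geodesic metric on the $\mathrm{CLE}_6$ gasket, and \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} proved that it is the scaling limit of the chemical distance on the triangular lattice. It follows from their work that the exponent $d_{\min}$ exists. As far as we know, however, no explicit upper bound below $4/3$ has been available.

Since $4/3-296/243>1/9$, Theorem~\ref{thm: main} shows that one can take $\delta=1/9$ in \eqref{eqn: dhs} on the triangular lattice. Together with \cite[Corollaries 1.2 and 1.3]{DMMY}, it also bounds the exponent of the $\mathrm{CLE}_6$ metric and that of the radial distance in the incipient infinite cluster. We do not determine $d_{\min}$. Our bound removes somewhat more than half of the gap between $4/3$ and the simulated value.

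The number $296/243$ is a convenient case of a slightly stronger result. For $0<\sigma<1/2$, put
\begin{equation}\label{eqn: dm}
d(\sigma)=\frac43-\frac{\sigma}{2}-\frac{\sigma^2}{12},\qquad
m(t)=e^{-\sigma t}\,\frac{2\cosh t+2}{(2\cosh t+1)^2},
\end{equation}
and let $\cK_\sigma$ be the symmetric operator on $L^2(\mathbb{R},m(t)\,dt)$ given by
\begin{equation}\label{eqn: K}
\cK_\sigma y(t)=\frac{3\sqrt3}{2\pi}\int_{\mathbb{R}}\frac{y(t')}{1+e^{3(t+t')}}\,m(t')\,dt'.
\end{equation}

\begin{thm}\label{thm: operator}
In the setting of Theorem~\ref{thm: main}, if $\|\cK_\sigma\|<1$, then $\EE[S_n\mid H_n]\le Cn^{d(\sigma)}$ for all $n\geq 1$.
\end{thm}

We prove that $\|\cK_{2/9}\|<1$, and $d(2/9)=296/243$. A numerical evaluation, which we do not use, indicates that the norm reaches $1$ near $\sigma=0.230$, where $d(\sigma)\approx1.214$.

The proofs in \cite{DHS1,DHS2} shorten the lowest crossing by means of rare local shortcuts. We instead define a path by a rule that never compares lengths and has a conformally invariant limit. This lets us study it with Liouville quantum gravity, using the welding theory of Ang, Holden and Sun \cite{AHS1,AHS2}. A precedent for obtaining a percolation exponent from conformal welding is the computation of the backbone exponent by Nolin, Qian, Sun and Zhuang \cite{NQSZ}.

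\section{Outline of the proof}

Put $x=2-d(\sigma)$. We construct an open path $\Gamma$ that visits a vertex at distance $\rho$ from the boundary with probability $O(\rho^{-x})$. Summing over vertices then gives Theorem~\ref{thm: operator}.

\begin{enumerate}
\item[Step 1.] \textbf{Construction of the path.} The region between two open paths is a chain of Jordan domains, which we call lenses. In each lens, we replace one boundary arc by the nearest open path that avoids it. We then do the same from the other side, and continue to alternate until the two paths coincide. The result is $\Gamma$ (Section~\ref{sec: Gamma}).

\item[Step 2.] \textbf{Arm estimates.} The lenses containing a given vertex form a Markov chain. If a lens shrinks by a large factor in one move and the vertex survives two further moves, then four or five arms surround the vertex. This gives uniform integrability (Section~\ref{sec: arms}).

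\item[Step 3.] \textbf{Passage to the limit.} In the scaling limit, a move is made by an $\SLE_{8/3}(-2/3;-4/3)$ curve and is described by a positive operator $T$ on functions of one variable (Section~\ref{sec: limit}). If the bound $O(\rho^{-x})$ failed, there would be a nonzero function $U\ge0$ with $U\le TU$ (Section~\ref{sec: iteration}).

\item[Step 4.] \textbf{Conformal welding.} A transform built from the weight $2$ quantum disk carries $T$ to $\cK_\sigma$. Hence no such $U$ exists when $\|\cK_\sigma\|<1$ (Section~\ref{sec: welding}). We bound $\|\cK_{2/9}\|$ in Section~\ref{sec: norm}.
\end{enumerate}

\section{Notations}

We treat site percolation on the triangular lattice $\mathbb{T}$ and bond percolation on $\mathbb{Z}^2$ together. Both have parameter $1/2$ and edges of length one. The box $B(n)$ is $[-n,n]^2$ on $\mathbb{Z}^2$, and the rhombus $\{j+ke^{i\pi/3}:|j|,|k|\le n\}$ on $\mathbb{T}$. A \underline{closed path} is a path of closed sites on $\mathbb{T}$, and a dual path crossing only closed edges on $\mathbb{Z}^2$. Crossings of general planar sets refer to the usual coloring of the plane by open and closed tiles, as in \cite{SS}.

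We write $\DD(z,t)$ for the disk of center $z$ and radius $t$, $\DD$ for the unit disk, and $A(t,t')$ for the annulus with radii $t\le t'$ around the vertex $z$ under consideration. In arm events, radii are understood up to an additive constant. The letters $c,C$ denote positive constants that may depend on $\sigma$ and may change from line to line.

A \underline{quad} $\cQ$ is a closed Jordan domain with two disjoint marked boundary arcs, and a crossing of $\cQ$ joins these arcs. Let $\Pi(\cQ)$ be the value given by Cardy's formula. It is a continuous function of the extremal distance $\lambda$ between the arcs, and $\Pi(\cQ)\le Ce^{-\pi\lambda/3}$. Marking the other two arcs changes $\Pi$ into $1-\Pi$. We use three facts about percolation, where $1\le t\le t'$.
\begin{enumerate}
\item[(A1)] The probability of an open or closed crossing of $A(t,t')$ is at most $C(t/t')^c$. Also $\PP(H_n)\ge c$.
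\item[(A2)] The probability that $A(t,t')$ is crossed by four disjoint arms of alternating colors is at most $Ct/t'$. So is the probability that it is crossed by five disjoint arms, four open and one closed.
\item[(C)] For each polygonal quad $\cQ$, the probability that $t\cQ$ has an open crossing tends to $\Pi(\cQ)$ as $t\to\infty$. By self-duality, the same holds for closed crossings.
\end{enumerate}
Item (A1) is the Russo--Seymour--Welsh theorem. Item (A2) is weaker than what is known; on $\mathbb{T}$ see \cite{SW,Nolin}. On $\mathbb{Z}^2$, the four-arm bound is in \cite[Appendix B]{SS}, and the five-arm exponent is $2$ by \cite{KSZ} and the color switching theorem of \cite{RS}. Item (C) is Cardy's formula, which we assume throughout in the case of $\mathbb{Z}^2$.

\section{Definition of $\Gamma$}\label{sec: Gamma}

\begin{df}
A \underline{lens} is a Jordan domain $D$ bounded by a lattice circuit, with two marked boundary vertices $a\ne b$ and a labelling $\sL,\sR$ of the two boundary arcs between them. We call $\sL$ the \underline{active} arc. The sites or edges of $\partial D$ are declared open. An open self-avoiding path from $a$ to $b$ in $\overline D$ is \underline{admissible} if it meets $\sL$ only at $a$ and $b$.
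\end{df}

The arc $\sR$ is admissible. As with the lowest crossing, there is a unique admissible path for which the region between it and $\sL$ is minimal. A \underline{move} replaces $\sL$ by this path.

Put $P_{-1}=\sL$ and $P_0=\sR$. Given $P_{k-1}$ and $P_k$, let $\Lambda_k$ be the closed region between them. It consists of their common part and finitely many lenses, in each of which we declare the arc of $P_{k-1}$ to be active. Making a move in each of these lenses transforms $P_{k-1}$ into a path $P_{k+1}$. The regions $\Lambda_k$ decrease, and their area decreases strictly as long as a lens remains. Thus the paths are eventually all equal to one open path $\Gamma$ from $a$ to $b$, and $\Gamma\subset\Lambda_k$ for every $k$.

The construction has the usual properties of extremal crossings.
\begin{enumerate}
\item[(P1)] The paths $P_1,\dots,P_k$ do not change if the configuration is modified inside the lenses of $\Lambda_k$. Conditional on these paths, the configuration inside the lenses is critical percolation.
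\item[(P2)] $P_{k+1}$ lies between $P_{k-1}$ and $P_k$, and $P_{k+1}\cap P_{k-1}\subset P_k$.
\item[(P3)] Each vertex of $P_{k+1}\setminus P_{k-1}$ is joined to $P_{k-1}$, up to one lattice step at each end, by a closed path lying between $P_{k+1}$ and $P_{k-1}$.
\end{enumerate}
The first two follow from the definition. The third follows from planar duality: otherwise an open path would bypass the vertex on the side of the active arc, contradicting minimality.

From now on, each lens $D$ carries a vertex $z$ in its interior. Let $\rho=\rho(D)$ be the distance from $z$ to $\partial D$, let $r=r(D)$ be the conformal radius of $D$ at $z$, and let $\theta(D)$ be the harmonic measure of the active arc from $z$. Then $1/2\le\rho\le r\le4\rho$. Put
\[
q(D)=\PP(z\in\Gamma),\qquad \rho_k=\dist(z,P_{-1}\cup\dots\cup P_k).
\]
If $z$ lies in a lens of $\Lambda_k$, we call that lens $D_k$ and write $r_k=r(D_k)$. In this case $\rho_k=\rho(D_k)$. Any expression involving $D_k$ is taken to be zero when $D_k$ does not exist. By (P1),
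\begin{equation}\label{eqn: markov}
q(D)=\EE[q(D_k)]+\PP(z\in\Gamma,\ \rho_k=0).
\end{equation}

The following is the main estimate of the paper. It is proved in Section~\ref{sec: iteration}.

\begin{prop}\label{prop: main}
Let $\sigma\in(0,1/2)$ satisfy $\|\cK_\sigma\|<1$, and put $x=2-d(\sigma)$. There is $C$ such that $q(D)\le C\rho(D)^{-x}$ for every lens $D$.
\end{prop}

Note that $2/3<x<1$ for $\sigma$ in this range.

\section{Arm estimates}\label{sec: arms}

\begin{lma}\label{lma: arms}
Let $k\ge1$ and suppose $z\in\Lambda_{k+2}$. There is $s\in[\rho_k,\rho_{k-1}]$ such that $A(\rho_k,s)$ is crossed by four open arms and one closed arm, and $A(s,\rho_{k-1})$ is crossed by four alternating arms.
\end{lma}
\begin{proof}
We may assume $\rho_k<\rho_{k-1}$. Then $P_k$ has a point $y$ at distance $\rho_k$ from $z$, while $P_{k-2}$ and $P_{k-1}$ avoid $\DD(z,\rho_{k-1})$. Put
\[
s=\min\{\rho_{k-1},\ \dist(z,P_k\cap P_{k+1})\}.
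\]
If $s<\rho_{k-1}$, take a vertex of $P_k\cap P_{k+1}$ nearest to $z$. By (P3), closed paths join it to $P_{k-2}$ and to $P_{k-1}$, and they lie on opposite sides of $P_k$. With the two halves of $P_k$, they give four alternating arms in $A(s,\rho_{k-1})$.

The path $P_{k+2}$ lies between $P_k$ and $P_{k+1}$, and $z$ lies between $P_{k+2}$ and $P_{k+1}$. So $P_{k+2}$ meets the segment $[z,y]$. By (P2), it is disjoint from $P_k$ in $\DD(z,s)$. Hence $P_k$ and $P_{k+2}$ give four disjoint open arms in $A(\rho_k,s)$. The closed arm comes from (P3), applied to a vertex of $P_k$ next to $y$.
\end{proof}

We next introduce a weight that measures the chance that $z$ survives one move from each side. Let $\cG(D)$ be the event that some modification of the configuration inside $\DD(z,\rho/4)$ produces $z\in\Lambda_2$, and put $g(D)=\PP(\cG(D))$. The event $\cG(D)$ is independent of the configuration in that disk, and
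\begin{equation}\label{eqn: qg}
q(D)\le\PP(z\in\Lambda_2)\le g(D).
\end{equation}

\begin{lma}\label{lma: overshoot}
For each $\alpha\in(0,1)$ there is $C$ such that for every lens $D$, every $k\in\{1,2\}$ and every $t>0$,
\begin{align}
\EE[g(D_k);\ \rho_k\le t]&\le Cg(D)(t/\rho)^{\alpha},\label{eqn: over1}\\
\PP(z\in\Gamma,\ \rho_k=0)&\le Cg(D)\rho^{-\alpha}.\label{eqn: over2}
\end{align}
\end{lma}
\begin{proof}
We may assume $t\ge1/2$. For $t<\rho/8$, let $\mathcal{A}(t)$ be the event that $A(t,\rho/8)$ can be divided into at most four concentric annuli, each crossed by one of the two arm patterns in (A2). For larger $t$, let it be the sure event. We round the three intermediate radii to powers of $2$ and use independence in disjoint annuli. For $t<\rho/8$ this gives
\[
\PP(\mathcal{A}(t))\le C\big(\log(\rho/t)\big)^3\,t/\rho,
\]
and so $\PP(\mathcal{A}(t))\le C(t/\rho)^\alpha$ in all cases. Moreover, $\mathcal{A}(t)$ is independent of $\cG(D)$.

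By (P1), the left side of \eqref{eqn: over1} is the probability that $D_k$ exists, $\rho_k\le t$, and $\cG(D_k)$ occurs. On this event, some modification inside $\DD(z,\rho_k/4)$ produces $z\in\Lambda_{k+2}$ without changing $P_1,\dots,P_k$. Therefore $\cG(D)$ occurs. Lemma~\ref{lma: arms}, applied to each of the first $k$ moves, shows that $\mathcal{A}(t)$ occurs in the modified configuration. It then occurs in the original one as well, and \eqref{eqn: over1} follows.

In the same way, the event in \eqref{eqn: over2} is contained in $\cG(D)\cap\mathcal{A}(1)$.
\end{proof}

\section{The scaling limit of one move}\label{sec: limit}

In this section, $(D^n)$ is any sequence of lenses with $r(D^n)\to\infty$, and $\phi_n:\DD\to D^n$ is a conformal map sending $0$ to the marked vertex $z_n$. It extends to a homeomorphism of the closures.

\subsection{Crossings of rough quads}

Nothing is assumed about the boundaries of the $D^n$, so we must first extend (C). The argument follows the proof of continuity of crossing probabilities in \cite{SS}.

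\begin{lma}\label{lma: cardy}
For every quad $\cQ\subset\overline\DD$, the probability that $\phi_n(\cQ)$ has an open crossing tends to $\Pi(\cQ)$. The same holds for closed crossings.
\end{lma}
\begin{proof}
The maps $\psi_n=(\phi_n-z_n)/r(D^n)$ form a normal family, so we may assume that they converge locally uniformly to a univalent map. If $\cQ\subset\DD$, the claim then follows from (C), by squeezing the quads $\psi_n(\cQ)$ between fixed polygonal ones.

We recall two estimates that are uniform in $n$, with lengths and diameters of images measured in the spherical metric.
\begin{itemize}
\item By the length--area lemma \cite[Section 2.2]{Pom}, for $w\in\overline\DD$ and small $\epsilon$, there is $t\in(\epsilon,\sqrt\epsilon)$ such that $\psi_n(\DD\cap\partial\DD(w,t))$ has length at most $C|\log\epsilon|^{-1/2}$.
\item By Beurling's estimate, a curve in $\DD$ of diameter at least $\delta$ has an image of diameter at least $c(\delta)>0$.
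\end{itemize}
Consider a curve of diameter at least $\delta$ that meets $\DD(w,\epsilon)$. By these estimates, its image under $\phi_n$ crosses an annulus that does not depend on the curve, and whose modulus tends to infinity as $\epsilon\to0$. So (A1) gives the following.
\begin{itemize}
\item[$(*)$] For fixed $\delta$, the probability that the image of some such curve is monochromatic tends to $0$, uniformly in $w$, as $n\to\infty$ and then $\epsilon\to0$.
\end{itemize}

Now identify $\cQ$ conformally with a rectangle $[0,\lambda]\times[0,1]$, to be crossed horizontally, and let $\cQ'=[\epsilon,\lambda-\epsilon]\times[\delta,1-\delta]$. Suppose that $\phi_n(\cQ')$ has an open crossing, and condition on the lowest one. Extend it to the sides of $\cQ$ by two horizontal segments of length $\epsilon$. If $\phi_n(\cQ)$ has no open crossing, then a closed curve runs from its top to its bottom, and this curve must meet one of the two segments. Until it first comes within a lattice step of them, it lies in the unexplored region. By $(*)$, the conditional probability of this event tends to $0$ as $n\to\infty$ and then $\epsilon\to0$.

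Letting $\delta\to0$, we find that the lower limit of the crossing probability is at least $\Pi(\cQ)$. The same bound for closed crossings in the other direction gives the upper limit.
\end{proof}

The second estimate in this proof also shows that the preimage under $\phi_n$ of a lattice step has diameter $o(1)$, uniformly in its position. Since $\Pi$ is continuous, Lemma~\ref{lma: cardy} is therefore insensitive to errors of one lattice step at the boundary of a quad.

\begin{lma}\label{lma: unbalanced}
If $\theta(D^n)\to\theta\in[0,1]$, then $\limsup_n g(D^n)\le C(\theta(1-\theta))^{1/6}$.
\end{lma}
\begin{proof}
It suffices to prove the bound $Ct^{1/6}$ for every small $t>\min\{\theta,1-\theta\}$. We work in $\overline\DD$, rotated so that the shorter arc is centered at $1$. For large $n$, this arc lies in $\DD(1,\pi t)$. Consider the two quads
\[
\cQ_1=\overline\DD\cap\{4t\le|\zeta-1|\le\sqrt t\},\qquad
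\cQ_2=\overline\DD\cap\{2\sqrt t\le|\zeta-1|\le1/2\},
\]
to be crossed from the inner to the outer side. By Lemma~\ref{lma: cardy}, the probability that either has a monochromatic crossing is eventually at most $Ct^{1/6}$. By the Schwarz lemma, the preimage of $\DD(z_n,\rho/4)$ lies in $\DD(0,1/4)$, away from both quads. It is thus enough to show that $z_n\notin\Lambda_2$ when there is no such crossing.

Suppose that the longer arc is active. Then $P_1$ consists of open paths attached to the shorter arc, so it cannot cross $\cQ_1$. Hence $z_n\notin\Lambda_1$.

Suppose instead that the shorter arc is active. By (P3), $P_1$ stays in $\DD(1,2\sqrt t)$. By (P2), $P_2$ does not touch the boundary outside this disk, so it cannot cross $\cQ_2$. Hence $z_n\notin\Lambda_2$.
\end{proof}

\subsection{The continuum move}

Let $\cS=\mathbb{R}\times(0,\pi)$, with $a=-\infty$ and $b=+\infty$. Let $\sL$ be the upper boundary line and $\sR$ the lower one. Let $\eta$ be the boundary, on the side of $\sR$, of the hull of an $\SLE_6$ from $a$ to $b$. By SLE duality \cite[Theorem 1.4]{MS}, $\eta$ is an $\SLE_{8/3}(-2/3;-4/3)$ curve, where the first weight is on the side of $\sL$. It is simple, its law is invariant under horizontal translations, and it touches $\sR$ arbitrarily far in both directions. We call the components between $\eta$ and $\sR$ its \underline{beads}. They are bounded Jordan domains.

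Take $z\in\cS$ with $\Im z=\pi\theta$, so that $\sL$ has harmonic measure $\theta$ from $z$. If $z$ lies in a bead, we say that it \underline{survives}. We then let $\theta'$ be the harmonic measure of $\sR$ from $z$ in that bead, and $r'$ be the ratio of the conformal radii of the bead and of $\cS$ at $z$. Write $\PP_\theta$ for the resulting law. For Borel $f\ge0$, define
\begin{equation}\label{eqn: T}
Tf(\theta)=\EE_\theta\big[(r')^{-x}f(\theta');\ z\text{ survives}\big].
\end{equation}
The use of $\sR$ in the definition of $\theta'$ reflects the change of active arc after each move.

\begin{prop}\label{prop: convergence}
Suppose $\theta(D^n)\to\theta\in(0,1)$. Let $\Phi$ be continuous on $[0,1]^2$ and vanish when either coordinate is zero. Then
\[
\EE\big[\Phi\big(\theta(D^n_1),\,r(D^n_1)/r(D^n)\big)\big]\to\EE_\theta[\Phi(\theta',r');\ z\text{ survives}].
\]
\end{prop}
\begin{proof}
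We work in $\overline\DD$, rotated so that the two arcs converge to arcs $\sL$ and $\sR$. Let $K_n$ be the preimage of the closed region between $P_{-1}$ and $P_1$. After passing to a subsequence and choosing a coupling, we may assume that $K_n\to K$ almost surely in the Hausdorff metric. The set $K$ is connected and contains $\sL$.

A \underline{cap} is a closed region $A$ separated from $\sL$ by a polygonal crosscut with both endpoints in the interior of $\sR$. Let $\cQ_A$ be the complementary quad, whose marked arcs are $\sL$ and the crosscut. By (P3) and planarity, $K_n$ meets $A$ exactly when the image of $\cQ_A$ has a closed crossing, up to one lattice step at its boundary. Applying Lemma~\ref{lma: cardy} to slightly larger and smaller caps gives
\begin{equation}\label{eqn: cap}
\PP(K\cap A\ne\emptyset)=\Pi(\cQ_A).
\end{equation}
The closed region between $\sL$ and $\eta$ also satisfies \eqref{eqn: cap}, by the locality of $\SLE_6$ and Cardy's formula for that process \cite{LSW1}.

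Let $O$ be the component of $0$ in $\overline\DD\setminus K$, if it exists and meets $\sR$. Otherwise put $O=\emptyset$. When nonempty, $O$ is an increasing union of caps containing $0$ in their interior. The union of two such caps, with its holes filled in, is again a cap. As in \cite{LSW2}, it follows that \eqref{eqn: cap} determines the law of $O$. Thus $O\cap\DD$ has the law of the bead containing $0$. Taking small caps in \eqref{eqn: cap} also shows that $K\cap\sR$ has zero length almost surely.

It remains to pass to the limit in $\Phi$. If $0\in K$, then either $D_1^n$ does not exist or $r(D_1^n)/r(D^n)$ is small, so the contribution tends to $0$. If $0\notin K$, then for large $n$ the preimage of $D_1^n$ is the component of $0$ in $\DD\setminus K_n$. Its conformal radius converges by the Carath\'eodory kernel theorem. Moreover, $\theta(D_1^n)$ is the probability that Brownian motion from $0$ reaches $\partial\DD$ without hitting $K_n$. A Brownian path that hits $K$ inside $\DD$ also hits $K_n$ with high probability, by Beurling's estimate, and the exit point almost surely avoids $K\cap\sR$. So $\theta(D_1^n)$ converges to the corresponding probability for $K$. This limit is the harmonic measure of $\sR$ in $O$, and it is zero if $O=\emptyset$.
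\end{proof}

We will use the following theorem about $T$. Its proof involves no lattice and is given in Section~\ref{sec: welding}.

\begin{thm}\label{thm: subsolution}
Let $\sigma$ and $x$ be as in Proposition~\ref{prop: main}. If a Borel function $U$ on $(0,1)$ satisfies
\[
0\le U(\theta)\le C(\theta(1-\theta))^{1/6}\quad\text{and}\quad U(\theta)\le TU(\theta)\qquad\text{for all }\theta,
\]
then $U$ vanishes identically.
\end{thm}

\section{Iteration}\label{sec: iteration}

In this section we prove Proposition~\ref{prop: main}. Fix $\nu\in(x,1)$ and $\alpha\in(x/\nu,1)$. Summing \eqref{eqn: over1} over dyadic values of $t$ gives, for $k\in\{1,2\}$ and $\epsilon\le1$,
\[
\EE\big[(r/r_k)^{x/\nu}g(D_k);\ r_k\le\epsilon r\big]\le Cg(D)\,\epsilon^{\alpha-x/\nu}.
\]
By H\"older's inequality and \eqref{eqn: qg}, it follows that
\begin{align}
\EE\big[(r/r_2)^xg(D_2)^\nu\big]&\le Cg(D)^\nu\,\PP(z\in\Lambda_2)^{1-\nu}\le Cg(D),\label{eqn: two}\\
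\EE\big[(r/r_1)^xg(D_1)^\nu;\ r_1\le\epsilon r\big]&\le C\epsilon^{\alpha\nu-x}.\label{eqn: ui}
\end{align}

For $N\ge1$, define
\[
M(N)=\sup\Big\{\frac{r(D)^xq(D)}{g(D)^\nu}:\ r(D)\le N,\ g(D)>0\Big\}.
\]
By \eqref{eqn: qg}, $M(N)\le N^x$. It suffices to show that $M$ is bounded. Suppose, to the contrary, that $M(N)\to\infty$. For large $N$ and $r(D)\le N$, put
\[
U_N(D)=r(D)^xq(D)/M(N),
\]
so that $U_N(D)\le g(D)^\nu$. By \eqref{eqn: markov} and \eqref{eqn: over2},
\begin{equation}\label{eqn: recursion}
U_N(D)\le\EE\big[(r/r_k)^xU_N(D_k)\big]+\frac{Cg(D)}{M(N)},\qquad k=1,2.
\end{equation}
Taking $k=2$ and using \eqref{eqn: two}, we obtain the stronger bound
\begin{equation}\label{eqn: stronger}
U_N(D)\le Cg(D).
\end{equation}

We now take an upper relaxed limit, a device from the theory of viscosity solutions \cite{BP}. For $\theta\in[0,1]$, let
\[
U(\theta)=\lim_{\delta\downarrow0}\ \sup\big\{U_N(D):\ N\ge1/\delta,\ r(D)\le N,\ |\theta(D)-\theta|\le\delta\big\},
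\]
with $\sup\emptyset=0$. The function $U$ is upper semicontinuous. We check that it contradicts Theorem~\ref{thm: subsolution}.

\paragraph{$U$ is not zero.} For each large $N$ there is a lens with $U_N(D)\ge\frac12g(D)^\nu>0$. Comparing with \eqref{eqn: stronger} gives $g(D)\ge c$, and hence $U_N(D)\ge c$, with constants independent of $N$. By compactness of $[0,1]$, $U$ is positive somewhere.

\paragraph{$U$ decays at the endpoints.} We have $U_N(D)\le r(D)^x/M(N)$. So if $N\to\infty$ and $U_N(D)$ stays bounded away from zero, then $r(D)\to\infty$. Lemma~\ref{lma: unbalanced} and \eqref{eqn: stronger} now give $U(\theta)\le C(\theta(1-\theta))^{1/6}$ on $[0,1]$.

\paragraph{$U$ is a subsolution.} Fix $\theta\in(0,1)$ with $U(\theta)>0$. Choose $N_n\to\infty$ and lenses $D^n$ with $\theta(D^n)\to\theta$ and $U_{N_n}(D^n)\to U(\theta)$. As above, $r(D^n)\to\infty$.

Let $f\ge U$ be continuous on $[0,1]$, with $f(0)=0$. By compactness, $U_N(D)\le f(\theta(D))+o(1)$ as $N\to\infty$, uniformly over lenses with $r(D)\le N$. Let $\chi$ be continuous on $[0,1]$, with $\mathbf{1}_{[\epsilon,1]}\le\chi\le\mathbf{1}_{[\epsilon/2,1]}$. We apply \eqref{eqn: recursion} with $k=1$, using \eqref{eqn: ui} on the event $r_1\le\epsilon r$ and Proposition~\ref{prop: convergence} on its complement. This gives
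\[
U(\theta)\le\EE_\theta\big[\chi(r')(r')^{-x}f(\theta');\ z\text{ survives}\big]+C\epsilon^{\alpha\nu-x}.
\]
Letting $f$ decrease to $U$, and then $\epsilon\to0$, we get $U(\theta)\le TU(\theta)$.

\medskip
These three properties contradict Theorem~\ref{thm: subsolution}. Hence $M$ is bounded, and Proposition~\ref{prop: main} follows. \qed

\section{Proof of Theorems~\ref{thm: main} and \ref{thm: operator}}

Let $D$ be obtained by enlarging $B(n)$ by one lattice step at the top and bottom and, on $\mathbb{T}$, also at the left and right. Let $a$ and $b$ be its bottom corners and $\sL$ its bottom side.

On $H_n$, there is an admissible path that goes up the left side, follows an open crossing of $B(n)$, and comes down the right side. Therefore $P_1$ avoids the top side of $D$. By (P2), so does $P_2$, and both paths meet the bottom side only at $a$ and $b$. The same is then true of $\Gamma\subset\Lambda_2$. Thus $\Gamma$ has a subpath from the left side to the right side whose intermediate vertices all lie in $D$. This subpath contains a crossing of $B(n)$ that is open in the original configuration. By Proposition~\ref{prop: main}, and since $x<1$,
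\[
\EE[S_n;H_n]\le1+\sum_{z\in D}\PP(z\in\Gamma)\le Cn\sum_{j=1}^{n+1}j^{-x}\le Cn^{2-x}=Cn^{d(\sigma)}.
\]
As $\PP(H_n)\ge c$, this proves Theorem~\ref{thm: operator}. Theorem~\ref{thm: main} follows on taking $\sigma=2/9$, which is allowed by Proposition~\ref{prop: norm} below. \qed

\section{Subsolutions and conformal welding}\label{sec: welding}

Our goal here is Theorem~\ref{thm: subsolution}. Put $\gamma=\sqrt{8/3}$ and $Q=\gamma/2+2/\gamma$. A quantum surface is a field $h$ on a domain, considered up to the conformal changes of coordinates $h\mapsto h\circ\psi+Q\log|\psi'|$.

Let $\cM_W$ be the infinite measure on quantum disks of weight $W$ with two marked boundary points \cite{AHS1}. Let $\ell_1$ and $\ell_2$ be the quantum lengths of the left and right boundary arcs. We embed samples of $\cM_2$ in $\cS$, with left arc $\sL$ and right arc $\sR$. The measure $\cM_2$ is invariant under the map $z\mapsto i\pi-z$, which exchanges the arcs. We use the following results.
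\begin{enumerate}
\item[(Q1)] \cite[Section 7.2]{AHS1}. Up to constant factors, the density of $(\ell_1,\ell_2)$ is $(\ell_1+\ell_2)^{-5/2}$ under $\cM_2$. Under $\cM_{4/3}$ it is
\[
p(\ell_1,\ell_2)=\frac{(\ell_1\ell_2)^{1/2}}{(\ell_1^{3/2}+\ell_2^{3/2})^2}.
\]
\item[(Q2)] \cite[Section 2.4]{AHS1}. To sample from $\cM_{2/3}$, take $\tau$ from a multiple of Lebesgue measure on $(0,\infty)$, and concatenate the disks of a Poisson process of intensity $\mathrm{Leb}_{[0,\tau]}\otimes\cM_2$. The left and right lengths are the sums of those of the disks.
\item[(Q3)] \cite[Theorem 2.2]{AHS1}. Cut a sample of $\cM_2$ along an independent $\SLE_{8/3}(-2/3;-4/3)$ curve. The joint law of the left and right parts is a constant times
\[
\iiint_{(0,\infty)^3}\cM_{4/3}(\ell_1,\ell)\times\cM_{2/3}(\ell,\ell_2)\,d\ell_1\,d\ell\,d\ell_2,
\]
where $\cM_W(\cdot,\cdot)$ is the disintegration over the two boundary lengths.
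\item[(Q4)] \cite[Theorem 2.13]{AHS2}. Translate a sample of $\cM_2$ horizontally by an amount drawn from Lebesgue measure. Up to a constant factor, the resulting field has the law of $\hat h+\mathbf{c}$. Here $\mathbf{c}$ has law $e^{(\gamma-Q)c}\,dc$, and $\hat h=h_0+(\gamma-Q)|\Re z|$, where $h_0$ is an independent Neumann Gaussian free field on $\cS$ with mean zero on $[0,i\pi]$.
\end{enumerate}

\subsection{Boundary lengths of the beads}

For a nonnegative functional $Y$ of a quantum disk, put
\[
\widehat Y(u,v)=\cM_2\big[Ye^{-u\ell_1-v\ell_2}\big].
\]
Let $Y^\Sigma$ be the sum of $Y$ over the beads of an independent curve $\eta$, averaged over $\eta$. In each bead, the left arc is the one on $\eta$. Finally, put
\[
\Psi(u,v)=\frac{u^{3/2}-v^{3/2}}{u-v}.
\]

\begin{lma}\label{lma: laplace}
For $u>0$ and $v\ge0$,
\begin{equation}\label{eqn: laplace}
\widehat{Y^\Sigma}(u,v)=\frac{3\sqrt3}{4\pi}\int_0^\infty\frac{w^{3/2}}{u^{3/2}+w^{3/2}}\,\frac{\widehat Y(w,v)}{\Psi(w,v)^2}\,dw.
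\end{equation}
\end{lma}
\begin{proof}
By (Q1), $\cM_2[1-e^{-w\ell_1-v\ell_2}]=c_1\Psi(w,v)$ for a constant $c_1>0$. So (Q2) and the Palm formula give
\[
\cM_{2/3}\Big[e^{-w\ell_1-v\ell_2}\sum_{\text{disks}}Y\Big]
=C\,\widehat Y(w,v)\int_0^\infty\tau e^{-c_1\tau\Psi(w,v)}\,d\tau
=C\,\frac{\widehat Y(w,v)}{\Psi(w,v)^2}.
\]
Next, $p(\ell_1,\ell)=-\frac23\partial_{\ell_1}\big[\ell^{1/2}/(\ell_1^{3/2}+\ell^{3/2})\big]$. Integrating by parts and substituting $\ell_1=\ell w/u$, we find
\[
\int_0^\infty e^{-u\ell_1}p(\ell_1,\ell)\,d\ell_1=\frac23\int_0^\infty\frac{w^{3/2}}{u^{3/2}+w^{3/2}}\,e^{-w\ell}\,dw.
\]
Inserting both identities in (Q3) proves \eqref{eqn: laplace}, with some constant $c_2$ in front of the integral that does not depend on $Y$.

To find $c_2$, take $Y=\ell_2$ and $v=0$. Then $Y^\Sigma=Y$ by (Q2) and (Q3), while $\widehat Y(u,0)=c_1u^{-1/2}$ and $\Psi(w,0)^2=w$. Hence
\[
1=c_2\int_0^\infty\frac{dw}{1+w^{3/2}}=c_2\,\frac{4\pi}{3\sqrt3}.\qedhere
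\]
\end{proof}

\subsection{From conformal radii to boundary lengths}

We relate $T$ to \eqref{eqn: laplace} through a second chaos measure. This is a first-moment form of the KPZ relation \cite{DS}. Put
\[
\xi=\frac\gamma2\Big(1-\frac\sigma2\Big),\qquad s=\frac{1-\sigma}{2}.
\]
Direct computation gives
\begin{equation}\label{eqn: exponents}
\xi Q-\frac{\xi^2}{2}=2-x,\qquad \frac2\gamma(\xi+\gamma-Q)=s,\qquad x+\frac{\xi^2}{2}=1+\frac{\sigma(1+\sigma)}{6}.
\end{equation}

Let $\mu_h=\lim_{\epsilon\to0}\epsilon^{\xi^2/2}e^{\xi h_\epsilon(z)}\,dz$, where $h_\epsilon$ is the circle average of $h$; see \cite{DS,RV}. If $\tilde h=h\circ\psi+Q\log|\psi'|$, then $\mu_{\tilde h}$ is the pullback of $\mu_h$ multiplied by $|\psi'|^{\xi Q-\xi^2/2-2}=|\psi'|^{-x}$. Writing $\mathrm{CR}(z)$ for the conformal radius of the domain at $z$, we see that the measure $\mathrm{CR}(z)^{-x}\mu_h(dz)$ does not depend on the coordinates.

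For Borel $f\ge0$ on $(0,1)$, define
\[
Y_f=\int_{\cS}f(\Im z/\pi)\,\mathrm{CR}(z)^{-x}\,\mu_h(dz),\qquad y_f(t)=\widehat{Y_f}(e^{2t},1).
\]

\begin{lma}\label{lma: transform}
The transform $f\mapsto y_f$ has the following properties.
\begin{enumerate}[(i)]
\item If $f(\theta)\le C(\theta(1-\theta))^{1/6}$, then $y_f$ is bounded.
\item If $y_f(t)=0$ for some $t$, then $f=0$ almost everywhere.
\item $y_{Tf}=\cK_\sigma y_f$.
\end{enumerate}
\end{lma}
\begin{proof}
Let $Y_f^0$ be the part of $Y_f$ coming from $[0,1]\times(0,\pi)$. Adding $c$ to the field multiplies $\mu_h$ by $e^{\xi c}$ and lengths by $e^{\gamma c/2}$. We apply (Q4) and integrate out $\mathbf{c}$, using the second identity in \eqref{eqn: exponents}. This gives
\begin{equation}\label{eqn: liouville}
\widehat{Y_f}(u,v)=C\,\EE\big[Y_f^0\,(u\ell_1+v\ell_2)^{-s}\big],
\end{equation}
where all quantities on the right are computed for the field $\hat h$. In particular, $\widehat{Y_f}$ is homogeneous of degree $-s$. On $[0,1]\times(0,\pi)$, we have
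\[
\mathrm{CR}(z)=2\sin\Im z,\qquad \EE\,\mu_{\hat h}(dz)\asymp(\sin\Im z)^{-\xi^2/2}\,dz.
\]
Since $\ell_1$ and $\ell_2$ are almost surely finite, (ii) follows.

For (i), bound $u\ell_1+v\ell_2$ below by $v\ell^0$, where $\ell^0$ is the quantum length of $[0,1]\subset\sR$. By Girsanov's theorem, weighting by $\mu_{\hat h}(dz)$ adds $\xi G(z,\cdot)$ to the field, where $G$ is the covariance of $h_0$. This shift is bounded below on $[0,1]$, uniformly for $z\in[0,1]\times(0,\pi)$. Also $\ell^0$ has finite negative moments \cite{RV}. Therefore
\[
y_f(t)\le C\int_0^1f(\theta)\,(\sin\pi\theta)^{-x-\xi^2/2}\,d\theta.
\]
The integral is finite by the third identity in \eqref{eqn: exponents}, because $\sigma(1+\sigma)<1$.

For (iii), let $Y$ be the functional $Y_f$ with the roles of the two arcs exchanged. Then $\widehat Y(w,v)=\widehat{Y_f}(v,w)$. The curve $\eta$ is independent of the field, so we may apply the change of coordinates in each bead. The sum of $Y$ over the beads is then
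\[
\int_{\cS}\mathbf{1}_{\{z\text{ survives}\}}\,f(\theta'(z))\,\big(r'(z)\,\mathrm{CR}(z)\big)^{-x}\,\mu_h(dz).
\]
Averaging over $\eta$ gives $Y^\Sigma=Y_{Tf}$. Now use \eqref{eqn: laplace} with $u=e^{2t}$, $v=1$ and $w=e^{-2t'}$. We have
\[
\widehat{Y_f}(1,w)=e^{2st'}y_f(t'),\qquad
\frac1{\Psi(w,1)^2}=e^{t'}\frac{2\cosh t'+2}{(2\cosh t'+1)^2},\qquad |dw|=2e^{-2t'}dt'.
\]
Since $2s-1=-\sigma$, the right side of \eqref{eqn: laplace} becomes $\cK_\sigma y_f(t)$.
\end{proof}

The transform does not see sets of measure zero, so we need one more observation.

\begin{lma}\label{lma: ac}
If $f=0$ almost everywhere, then $Tf(\theta)=0$ for every $\theta\in(0,1)$.
\end{lma}
\begin{proof}
Fix $\theta$ and a null set $E\subset(0,1)$. The line $\{\Im z=\pi\theta\}$ meets the beads in countably many bounded open segments, whose endpoints lie on $\eta$. On each segment, $\theta'(z)$ is the restriction of a positive harmonic function, and it tends to zero at the endpoints. It is therefore real-analytic and nonconstant, so it takes values in $E$ only on a set of zero length. By Fubini's theorem and the translation invariance of $\eta$, we get $\PP_\theta(z\text{ survives},\ \theta'\in E)=0$.
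\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: subsolution}]
By Lemma~\ref{lma: transform}(i), $y_U$ is bounded. As $m$ is integrable, $y_U\in L^2(m(t)\,dt)$. By (iii), $0\le y_U\le y_{TU}=\cK_\sigma y_U$. Since $\|\cK_\sigma\|<1$, this forces $y_U=0$ almost everywhere. By (ii), $U=0$ almost everywhere. Finally, Lemma~\ref{lma: ac} gives $U\le TU=0$ everywhere.
\end{proof}

\section{The norm of $\cK_{2/9}$}\label{sec: norm}

\begin{prop}\label{prop: norm}
$\|\cK_{2/9}\|\le0.998$.
\end{prop}
\begin{proof}
By the Schur test, it suffices to find a positive function $\varphi$ with $\cK_{2/9}\varphi\le0.998\,\varphi$. Put $F(t)=1/(1+e^{3t})$, and define
\begin{equation}\label{eqn: phi}
\varphi(t)=\frac{3\sqrt3}{4\pi}\sum_{j\in\mathbb{Z}}a_j\,m(j/2)\,F(t+j/2),
\end{equation}
with the coefficients $a_j$ in the table below. The second column is rounded; in its first and last rows it shows the sum over the indicated range of $j$. The last column is an upper bound obtained by summing \eqref{eqn: phi}. Since $m(t)\le e^{-7|t|/9}$, the tails of the series are dominated by geometric ones.
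\[
\begin{array}{c|c|c|c}
j & m(j/2) & a_j & \varphi(j/2)\le\\ \hline
\le-4 & 0.64609 & 1 & 0.996\\
-3 & 0.28752 & 0.970 & 0.957\\
-2 & 0.38043 & 0.920 & 0.915\\
-1 & 0.44876 & 0.850 & 0.842\\
0 & 0.44444 & 0.740 & 0.735\\
1 & 0.35934 & 0.610 & 0.603\\
2 & 0.24392 & 0.470 & 0.466\\
3 & 0.14762 & 0.345 & 0.342\\
4 & 0.08404 & 0.245 & 0.243\\
\ge5 & 0.10227 & 0.170 & 0.168
\end{array}
\]
The function $\varphi$ is decreasing, so the first and last rows require only $\varphi(-\infty)=0.9957\ldots$ and $\varphi(5/2)=0.1675\ldots$. The table shows that
\begin{equation}\label{eqn: grid}
\varphi(j/2)\le0.996\,a_j\quad\text{for all }j\in\mathbb{Z}.
\end{equation}

Fix $t\in\mathbb{R}$ and put $I(t')=\frac{3\sqrt3}{2\pi}F(t+t')\,m(t')\,\varphi(t')$, so that $\cK_{2/9}\varphi(t)=\int I$. By \eqref{eqn: phi} and \eqref{eqn: grid},
\begin{equation}\label{eqn: trapezoid}
\frac12\sum_{j\in\mathbb{Z}}I(j/2)\le0.996\,\varphi(t).
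\end{equation}

It remains to compare this sum with the integral. The function $I$ is analytic in the strip $|\Im t'|\le\pi/4$ and decays there at infinity. For real $t'$ and $|b|\le\pi/4$, we have
\[
|F(t'+ib)|\le\frac{F(t')}{\cos(3\pi/8)},\qquad
|\varphi(t'+ib)|\le\frac{\varphi(t')}{\cos(3\pi/8)},\qquad
|m(t'+ib)|\le2m(t').
\]
The first bound follows from $|1+Xe^{i\beta}|\ge(1+X)\cos(\beta/2)$ for $X>0$ and $|\beta|<\pi$, and it implies the second. The third follows from $\Re(2\cosh(t'+ib)+1)\ge(2\cosh t'+1)\cos b$. Together they give $|I(t'+ib)|\le14\,I(t')$.

For a function analytic and decaying in a strip of half-width $b_0$, whose $L^1$ norms on horizontal lines are at most $J$, the trapezoidal rule with step $\Delta$ has error at most $2J/(e^{2\pi b_0/\Delta}-1)$ \cite[Theorem 5.1]{TW}. With $b_0=\pi/4$ and $\Delta=1/2$, this yields
\[
\Big|\frac12\sum_{j\in\mathbb{Z}}I(j/2)-\int I\,\Big|\le\frac{28}{e^{\pi^2}-1}\int I\le0.002\int I.
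\]
By \eqref{eqn: trapezoid}, $\cK_{2/9}\varphi(t)\le(0.996/0.998)\,\varphi(t)\le0.998\,\varphi(t)$.
\end{proof}

\end{document}
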